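\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\G{\Gamma}
\def\om{\omega}
\def\e{\varepsilon}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\ov{\overline}
\def\wt{\widetilde}
\newcommand{\step}[2]{\medskip\noindent{\em Step #1. #2}\medskip\par\noindent}

\title[Generic Points on General Hyperbolic Surfaces]{Generic Points for the Horocycle Flow on Hyperbolic Surfaces with Critical Exponent above One Half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an equidistribution theorem for individual horocycles on every hyperbolic surface with critical exponent $\delta>1/2$, with no assumption on its topology or symmetry. If the geodesic ray of a vector escapes sublinearly, then all the two-sided ratio limits along its horocycle are Burger--Roblin measures of dimension $\delta$. In particular, all such horocycles equidistribute when the surface is of divergence type. The bound $1/2$ is sharp. On a class of surfaces which contains all surfaces of bounded geometry quasi-isometric to nilpotent groups, sublinear escape characterizes the generic points of the volume. We deduce that a criterion for genericity proposed by Sarig and Schapira holds on all nilpotent covers of compact surfaces, and fails on all Liouville regular covers of exponential growth.
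\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Generic Points}
Let $M=\G\backslash\HH$ be a hyperbolic surface, with $\G$ a non-elementary torsion free Fuchsian group. We write $g^s$ and $h^t$ for the geodesic flow and the stable horocycle flow on $T^1M$. A vector $\om$ is {\em generic} for a horocycle invariant Radon measure $m\neq0$ if
$$
\frac{\int_0^T f_1(h^t\om)dt}{\int_0^T f_2(h^t\om)dt}\xrightarrow[T\to\infty]{}\frac{m(f_1)}{m(f_2)}\quad\text{whenever }f_1,f_2\in C_c(T^1M),\ m(f_2)\neq0 .
$$
It is {\em symmetrically generic} if this holds for the integrals over $[-T,T]$. When $m$ is ergodic almost every vector is symmetrically generic, but the ratio ergodic theorem does not exhibit a single one. One would like to recognize such vectors from their geodesic rays.

\subsection*{Horocycle Flows}
For finitely generated $\G$ this was done by Furstenberg \cite{F}, Dani \& Smillie \cite{DS}, Burger \cite{Bu} and Schapira \cite{Sc1,Sc2}; see Edwards \cite{E} for rates. For infinitely generated $\G$ much is known about the invariant measures \cite{LeS,Sa,LL,CK}, and far less about individual orbits.

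Sarig \& Schapira \cite{SS} found the generic points on $\Z^d$--covers of compact surfaces. (Dolgopyat \& Sarig \cite{DoS} treat the analogous problem for a $\Z$--periodic translation surface.) Their proof uses symbolic dynamics and Fourier analysis on the deck group, and their answer is homological. They asked for a criterion which has a meaning on a general surface, and they suggested the following one. Let $w_T=w_T(\om)\in M$ be the base point of $g^T\om$, and consider the condition
\begin{equation}\label{SS}
\tfrac1T\ln F(w_T)\xrightarrow[T\to\infty]{}0\quad\text{for every minimal positive eigenfunction $F$ of $\Delta$.}
\end{equation}
We say that $M$ satisfies the {\em Sarig--Schapira criterion} if (\ref{SS}) is equivalent to genericity for the volume. They showed that $\Z^d$--covers do, and asked whether other Liouville surfaces do, or even all of them. ($M$ is {\em Liouville} if it has no non-constant bounded harmonic functions. These are the surfaces whose volume is horocycle ergodic \cite{K2}.)

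In this paper we give an equidistribution theorem which needs no periodicity, and we use it to answer this question.

\subsection*{Ground States}
Let $\delta$ be the critical exponent of $\G$. If $\delta\geq\frac12$, the bottom of the spectrum of $-\Delta$ on $M$ is $\delta(1-\delta)$ \cite{Su2}. A {\em ground state} is a positive function on $M$ such that $\Delta F=\delta(\delta-1)F$. Ground states are the Poisson transforms $F(z)=\int P(z,\xi)^\delta d\nu(\xi)$ of the $\G$--conformal measures $\nu$ of dimension $\delta$ on $\partial\HH$. They always exist. If $\G$ is of {\em divergence type}, that is, its Poincar\'e series diverges at $\delta$, then they are all proportional \cite{Su1,Su2,R2}.

A ground state defines the {\em Burger--Roblin measure}
$$
dm_F:=P(z,\xi)^\delta\,d\nu(\xi)\,dA(z),
$$
where a vector is described by its base point $z$ and its forward endpoint $\xi$, and $dA$ is the area. This measure projects to $F\,dA$, and $m_1$ is the volume. The $m_F$ are exactly the non-zero horocycle invariant Radon measures such that
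\begin{equation}\label{scaling}
m(f\circ g^\sigma)=e^{(1-\delta)\sigma}m(f)\qquad(\sigma\in\R,\ f\in C_c(T^1M)),
\end{equation}
see \cite{Ba,LeS}.

\subsection*{Main Results}
Fix $o\in M$. We say that $\om$ has {\em speed zero} if
$$
\lim_{T\to\infty}\tfrac1T\,d_M(o,w_T)=0 .
$$
We say that $M$ has {\em bounded geometry} if the injectivity radius at its points is bounded away from zero and from infinity.

\begin{thm}\label{main}
Let $M$ be any hyperbolic surface with $\delta>\frac12$, and let $\om$ have speed zero. Let $f_0\in C_c(M)$ be non-negative and not identically zero. Then $\int_{-T}^Tf_0(h^t\om)dt=T^{\delta+o(1)}$, and every sequence $T_n\to\infty$ has a subsequence along which, for some ground state $F$,
$$
\frac{\int_{-T_n}^{T_n}f(h^t\om)dt}{\int_{-T_n}^{T_n}f_0(h^t\om)dt}\longrightarrow m_F(f)\qquad\text{for all }f\in C_c(T^1M).
$$
If $M$ has bounded geometry, the same holds for the integrals over $[0,T]$.
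\end{thm}

\begin{cor}\label{cor}
Let $M$ be any hyperbolic surface with $\delta>\frac12$.
\begin{enumerate}
\item Suppose the ground state $F$ is unique up to a constant factor, as it is when $\G$ is of divergence type. Then every vector of speed zero is symmetrically generic for $m_F$.
\item Every horocycle ergodic invariant Radon measure which gives positive mass to $\{\om:\liminf_{T\to\infty} d_M(o,w_T)/T=0\}$ is of the form $m_F$.
\end{enumerate}
\end{cor}

For example, if the geodesic flow is ergodic, then every vector of speed zero is symmetrically generic for the volume. This applies to the complement of any closed discrete set of at least two points in $\mathbb C$. The theorems of Furstenberg and Burger are the compact and convex cocompact cases of theorem \ref{main}.

The theorem is false for $\delta=\frac12$, even for closed geodesics (section \ref{half}). Two-sided integrals are needed in general, because one half of a horocycle may leave through a funnel \cite{Sc2}.

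Speed zero is not always necessary for genericity: deep excursions into cusps are harmless by \cite{DS}. It is necessary on the following class. A {\em geometric limit} of $M$ is a surface $\G'\backslash\HH$, where $\G'$ is a Chabauty limit of conjugates of $\G$. Call $M$ {\em uniformly Liouville} if it has bounded geometry, and none of its geometric limits ($M$ included) carries a non-constant positive harmonic function.

\begin{thm}\label{iff}
On a uniformly Liouville surface, a vector is generic for the volume iff it is symmetrically generic for the volume, iff it has speed zero.
\end{thm}

Every surface of bounded geometry which is quasi-isometric to a finitely generated nilpotent group is uniformly Liouville. Indeed its geometric limits are of the same kind, and such surfaces satisfy the scale invariant Harnack inequality \cite{CS}. So one may, for instance, perturb each Fenchel--Nielsen coordinate of a $\Z^d$--cover separately by a bounded amount.

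Finally we turn to regular covers. A Liouville regular cover has an amenable deck group \cite{LyS}, so we assume amenability.

\begin{thm}\label{covers}
Let $M$ be a regular cover of a compact hyperbolic surface, with amenable deck group $G$. The following are equivalent:
\begin{enumerate}
\item[(a)] every positive harmonic function on $M$ is constant;
\item[(b)] every vector of speed zero is generic for the volume;
\item[(c)] the generic vectors of the volume are exactly the vectors of speed zero.
\end{enumerate}
The Sarig--Schapira criterion holds if $G$ is virtually nilpotent, and it fails if $G$ has exponential growth.
\end{thm}

Polycyclic covers are Liouville \cite{K1}. Thus a cover whose deck group is $\Z^2\rtimes_A\Z$, with $A$ a hyperbolic matrix, is a Liouville surface on which the criterion fails. By the alternatives of Milnor--Wolf and Tits, when the group $G$ in theorem \ref{covers} is solvable or linear, the criterion holds iff $G$ is virtually nilpotent.

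\subsection*{The Proof}
We express horocycle integrals through positive solutions of the wave equation on $M$. The use of this equation for counting orbit points is due to Lax \& Phillips \cite{LaP}, and Burger \cite{Bu} used a related differential equation for horocycles. In their setting the ground state is an isolated eigenvector, and it gives the main term. In ours there is no spectral gap, and no main term is available.

Instead we prove a differential Harnack inequality (lemma \ref{key}): a positive damped wave which is not exponentially small varies slowly in time. The damping coefficient is $2\delta-1$, which is why $\delta>\frac12$ is needed. The inequality has the shape of Hamilton's estimate for the heat equation \cite{H}. The wave equation has no suitable maximum principle, so we use entropy, an idea suggested by Sa\u{g}lam's work on symmetric matrices \cite{Sag}. Slow variation then forces (\ref{scaling}) in the limit. No classification of invariant measures is used.

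For the converse we follow the plan of \cite{SS}, and find the displacement of one geodesic by averaging over many geodesics with nearly the same endpoints. Their exchanges of symbolic blocks are replaced by a conservation law.

\subsection*{Notational Convention}
$C$ and $D$ denote positive constants which may change from line to line. $a=e^{\pm c}b$ stands for $|\ln(a/b)|\leq c$. A function on $M$ is also regarded as a function on $\HH$ and on $T^1M$, and a point of $M$ and a chosen lift get the same name. The distances on $\HH$ and $M$ are $d$ and $d_M$.

\section{Preparations: Orbit Counts and Waves}

\subsection*{Generalities}
We use the upper half plane, where
\begin{equation}\label{dist}
2\cosh d(x+ie^s,x'+ie^\sigma)=2\cosh(s-\sigma)+(x-x')^2e^{-s-\sigma}.
\end{equation}
After conjugating $\G$, any given $\om$ is in {\em standard position}: it lifts to the upward vector at $i$. Then $g^\sigma h^x\om$ lifts to the upward vector at $x+ie^\sigma$.

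Let $N(z,w,R):=\#\{\gamma\in\G:d(z,\gamma w)\leq R\}$ and $N(R):=N(o,o,R)$. By Roblin \cite{R1},
\begin{equation}\label{roblin}
N(R)=e^{\delta R+o(R)}.
\end{equation}
Since $\G$ is not amenable, there is a finite $\Sigma\subset\G$ such that $|E\Sigma|\geq2|E|$ for all finite $E\subset\G$. Hence there is $D_0$ such that
\begin{equation}\label{doubling}
N(z,o,R+D_0)\geq2N(z,o,R)\quad\text{for all }z,R.
\end{equation}

The next lemma puts many orbit points underneath any given one.

\begin{lem}\label{below}
There is $C_0\geq1$ with the following property. For every $p=x+iy\in\G o$ there is an at most $C_0$-to-one map $q\mapsto q^\ast$ of $\G o$ to itself such that
$$
B(q^\ast,1)\subset\{z:|\mathrm{Re}\,z-x|\leq C_0y\}\quad\text{and}\quad\mathrm{Im}\,q^\ast=e^{\pm C_0}ye^{-d(o,q)}.
$$
\end{lem}
\begin{proof}
$\G$ fixes no boundary point, so for all $\xi\in\partial\HH$ and $q\in\ov\HH$ some $\gamma\in\G$ has $\gamma q\neq\xi$. By compactness there are a finite $\Sigma\subset\G$ and $\theta>0$ such that, for all $\xi$ and $q$, some $\gamma\in\Sigma$ puts $\gamma q$ at Euclidean distance at least $\theta$ from $\xi$, in the disc model centered at $o$.

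Write $p=\gamma_0o$, take $\xi=\gamma_0^{-1}\infty$, and set $q^\ast:=\gamma_0\gamma q$. In the disc model centered at $p$, the Euclidean distance from $q^\ast$ to $\infty$ is $2y/|q^\ast-\bar p|$. So $|q^\ast-\bar p|\leq 2y/\theta$. By (\ref{dist}), $y/\mathrm{Im}\,q^\ast$ is then comparable to $e^{d(p,q^\ast)}$, and $d(p,q^\ast)=d(o,q)+O(1)$.
\end{proof}

\subsection*{Bounded Geometry}
In this subsection $M$ has bounded geometry. The first lemma plays the part of the change of suffix in \cite{SS}. For $z=x+iy$ and $O\subset\ov\HH$, let $O_z:=x+yO$.

\begin{lem}\label{steer}
For every open $O\subset\ov\HH$ which meets $\partial\HH$ there is $D$ such that, for all $z,q\in\HH$, some $\gamma\in\G$ satisfies $d(z,\gamma z)\leq D$ and $\gamma q\in O_z$.
\end{lem}
\begin{proof}
The Chabauty closure of the set of conjugates of $\G$ is compact, and each of its elements $\G'$ uniformizes a surface of bounded geometry. No half plane embeds in this surface, so the limit set of $\G'$ is $\partial\HH$. Hence for every $q\in\ov\HH$ some $\gamma\in\G'$ has $\gamma q\in O$. For all nearby pairs $(\G',q)$, an element close to $\gamma$ does the same. By compactness we can always take $d(i,\gamma i)\leq D$. Now conjugate by $\zeta\mapsto x+y\zeta$.
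\end{proof}

The number of $\gamma$ with $d(z,\gamma z)\leq D$ is bounded uniformly in $z$. So the resulting map $q\mapsto\gamma q$ has bounded multiplicity, and it changes the distance to $z$ by at most $D$.

Define $\cA(f,\om,R):=\int_0^{e^R}f(h^tg^{-R}\om)dt$. Then
\begin{equation}\label{renorm}
\cA(f,g^T\om,T+\tau)=e^\tau\int_0^{e^T}(f\circ g^{-\tau})(h^t\om)dt.
\end{equation}

\begin{lem}\label{counts}
There are $C,D$ and a non-negative $f_1\in C_c(M)$ such that:
\begin{enumerate}
\item If $\om$ is based at $w$ and $R\geq1$, then
$$N(w,o,R)\leq\cA(f_1,\om,R)\leq CN(w,o,R+D).$$
This remains true if $\cA$ is defined by integrating over $[-e^R,e^R]$.
\item $\int_MN(z,o,t)N(z,w,t')dA(z)\leq CN(w,o,t+t'+D)$ for all $w$ and $t,t'\geq0$.
\item For every $\frac1D$--Lipschitz path $p:[0,\infty)\to M$ there is a vector $\om$ such that $d_M(w_t(\om),p(t))\leq D$ for all $t\geq0$.
\end{enumerate}
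\end{lem}
\begin{proof}
(1) Put $\om$ in standard position. The arc $\{x+ie^{-R}:|x|\leq1\}$ lies in $B(i,R+2)$, and it meets a ball of given radius in a set of bounded length. This gives the upper bound, for any $f_1$.

By (\ref{doubling}), at least $N(w,o,R)$ points of $\G o$ are at a distance between $R$ and $R+D_0$ from $i$. Move them into $O=\{|\zeta-\frac12|<\frac14\}$ using lemma \ref{steer}. By (\ref{dist}) the new points have height $e^{-R+O(1)}$, so each is at a bounded distance from a subarc of $\{x+ie^{-R}:0\leq x\leq1\}$ of length one. The lower bound follows if $f_1\geq CN(\cdot,o,D)$ with $C,D$ large.

(2) Apply lemma \ref{steer} with two sets $O,O'$ whose closures are disjoint. A geodesic segment from $O_z$ to $O'_z$ passes at a bounded distance from $z$. So $N(z,o,t)N(z,w,t')$ is at most $C$ times the number of pairs $(\gamma,\gamma')$ with
$$
d(z,\gamma o)\leq t+D,\qquad d(z,\gamma'w)\leq t'+D,\qquad d(z,[\gamma o,\gamma'w])\leq D.
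$$
For a given pair, the set of such $z\in\HH$ has area at most $C(t+t'+4D+1-d(\gamma o,\gamma'w))_+$. Unfolding, we bound the integral by $C\int_0^{t+t'+4D+1}N(w,o,s)ds$. Now use (\ref{doubling}).

(3) Let $D_1$ be the constant of lemma \ref{steer} for $O=\{|\zeta|<1/e\}$, and conjugate $\G$ so that $z_0=i$ is a lift of $p(0)$. Suppose $z_j=x_j+ie^{-t_j}$ satisfies $d_M(z_j,p(t_j))\leq1$. Then $p(t_j)$ has a lift $z_{j+1}$ with $|z_{j+1}-x_j|<e^{-t_j-1}$ and $d(z_j,z_{j+1})\leq D_1+1$. Thus $1\leq t_{j+1}-t_j\leq D_1+1$, and the construction continues if $D\geq D_1+1$. The $x_j$ tend to some $\xi$, and $|\xi-x_j|\leq e^{-t_j}$. The geodesic $t\mapsto\xi+ie^{-t}$ is as required when $D$ is large.
\end{proof}

\subsection*{Waves}
We return to a general $M$. For smooth $f$ and $t\geq0$ let
\begin{equation}\label{kernel}
S_tf(z):=\frac1{2\pi}\int_{B(z,t)\subset\HH}\frac{f(w)\,dA(w)}{\sqrt{2\cosh t-2\cosh d(z,w)}}.
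\end{equation}
This is the solution of $u_{tt}=(\Delta+\frac14)u$ with $u(0)=0$, $u_t(0)=f$ \cite{LaP}. The operator $S_t$ is symmetric, and it preserves positivity and $C_c^\infty(M)$.

Fix a non-zero, non-negative $\phi\in C_c^\infty(0,1)$, and let $\phi_w:=\sum_{\gamma}\phi(d(\cdot,\gamma w))$. There is $C$ such that for all $z,w$ and $t\geq1$,
\begin{equation}\label{wavecount}
C^{-1}N(z,w,t-1)\leq e^{t/2}S_t\phi_w(z)\leq CN(z,w,t+1).
\end{equation}
Indeed $\cosh t-\cosh r$ is comparable to $e^t\min(1,t-r)$ for $0\leq r<t$, and a unit ball meets each circle about $z$ in a set of bounded length.

Suppose $\delta>\frac12$, and fix a ground state $F_0$. Define
$$
b:=2\delta-1,\qquad d\mu:=F_0^2dA,\qquad\cL u:=F_0^{-2}\mathrm{div}(F_0^2\nabla u),
$$
$$
P_tf:=be^{-bt/2}F_0^{-1}S_t(F_0f),\qquad\cB:=\{f\in C_c^\infty(M):0\leq f\leq1,\ \mu(f)\leq1\}.
$$
Since $(\Delta+\frac14)F_0=\frac{b^2}4F_0$, the function $u=P_tf$ solves the damped wave equation
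$$
\Box u:=u_{tt}+bu_t-\cL u=0,\qquad u(0)=0,\quad u_t(0)=bf,
$$
and $P_t1=1-e^{-bt}$. As $P_t$ is positive and $\mu$--symmetric, $P_t\cB\subset\cB$.

For functions $u,v$ of $(t,z)$, one of which has compact support in $z$, let
$$
\Omega(u,v):=\int_M(buv+u_tv-uv_t)\,d\mu .
$$
Call $v$ a {\em backward solution} if $v_{tt}-bv_t=\cL v$. For such $v$, integration by parts gives
\begin{equation}\label{pairing}
\frac{d}{dt}\Omega(u,v)=\int_M(\Box u)\,v\,d\mu.
\end{equation}
In particular $\Omega(P_tf,P_{T-t}f')$ is constant for $0\leq t\leq T$. Evaluating it at $t=T$, we get
\begin{equation}\label{glue}
\Omega(P_tf,P_{T-t}f')=b\int_Mf'\,P_Tf\,d\mu .
\end{equation}

\section{Proof that a Vector of Speed Zero Equidistributes}

Throughout this section $\delta>\frac12$. We prove

\begin{prop}\label{arcs}
Let $\om$ be in standard position. Suppose $p_n=x_n+ie^{T_n}\in\G o$ with $T_n\to\infty$, and let $J_n$ be intervals such that
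$$
J_n\supset[x_n-C_0e^{T_n},x_n+C_0e^{T_n}],\qquad|J_n|=e^{T_n+o(T_n)}.
$$
Set $\lambda_n(f):=\int_{J_n}f(h^x\om)dx$. There are $a_n=e^{\delta T_n+o(T_n)}$ such that the sequence $\lambda_n/a_n$ is vaguely precompact, and each of its limit points is $m_F$ for some ground state $F$.
\end{prop}

\begin{proof}[Proof of theorem \ref{main} and corollary \ref{cor}]
Let $r(T):=d_M(o,w_T)$, and let $p=x+iy$ be a point of $\G o$ closest to $ie^T$. Then $y=e^{\pm r(T)}e^T$ and $|x|\leq e^{T+r(T)}$. So along any sequence with $r(T)/T\to0$, the proposition applies to $J=[-\ell,\ell]$, where $\ell:=(C_0+1)e^{T+r(T)}$. This $\ell$ is continuous in $T$, and so it takes all large values. Since $m_F(f_0)>0$ for all $F$, we get the two-sided statement of the theorem, and part (1) of the corollary. For part (2), apply the same argument to a vector which is symmetrically generic for the given measure and has $\liminf r(T)/T=0$.

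If $M$ has bounded geometry, use lemma \ref{steer} at $z=ie^T$ to move $p$ into the set $\{|\zeta-e^T/2|<e^T/(4C_0)\}$. The new point is at distance $o(T)$ from $ie^T$, so the proposition applies to it and to $J=[0,e^T]$.
\end{proof}

Proposition \ref{arcs} rests on the following inequality. Let $L:=b/16$ and $k_0(\tau):=\frac L2e^{-L|\tau|}$. Given $f,f'\in\cB$, define
$$
c(t):=\int_Mf'\,P_tf\,d\mu\quad(t\geq0),\qquad c(t):=0\quad(t<0),\qquad\bar c:=k_0\ast k_0\ast c.
$$
Note that $0\leq c\leq1$, and that $c=(1-L^{-2}\partial_t^2)^2\bar c$ as distributions.

\begin{lem}[Key Lemma]\label{key}
There are $C,T_0$, which depend only on $\delta$, such that for all $f,f'\in\cB$ and $T\geq T_0$,
$$
\bar c(T)\geq e^{-LT/8}\ \Longrightarrow\ \frac{|\bar c\,'(T)|}{\bar c(T)}\leq\frac CT\ln\frac2{\bar c(T)}.
$$
\end{lem}

We first derive the proposition from the lemma.

\subsection*{Proof of Proposition \ref{arcs}}
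We drop the index $n$ from $T_n,J_n,p_n$. Fix $f\in C_c^\infty(M)$ with $f\geq\phi_o$, and a probability density $\vartheta\in C_c^\infty(0,1)$. Let
$$
I_f(\sigma):=e^{-\sigma/2}\lambda_n(f\circ g^\sigma)=e^{-\sigma/2}\int_Jf(x+ie^\sigma)dx.
$$
Choose a smooth $\chi$ with $1_J\leq\chi\leq1_{J+[-1,1]}$, and define
$$
\wt\psi(x+ie^s):=\chi(x)e^{s/2}\vartheta(s-\tfrac T2),\quad\psi:=\sum_{\gamma\in\G}\wt\psi\circ\gamma,\quad W(\tau):=\int_M\psi\,S_{T/2+\tau}f\,dA.
$$

\step{1}{$\int_{-C_0-1}^\infty I_f(\sigma)d\sigma\geq e^{\delta T-o(T)}$.}
The left side is the integral of $y^{1/2}f\,dA$ over $\{x+iy:x\in J,\ y\geq e^{-C_0-1}\}$. By lemma \ref{below}, this region contains $B(q^\ast,1)$ for every $q\in\G o$ with $d(o,q)\leq T$. Since $f\geq\phi_o$, the integral is at least $N(T)/C$. Now use (\ref{roblin}).

\step{2}{Uniformly for bounded $\tau$,
\begin{equation}\label{W}
W(\tau)=\frac12\int\vartheta(s)\int_{s-\tau}^\infty I_f(\sigma)\,d\sigma\,ds+O(e^{T/2+o(T)}).
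\end{equation}}
By (\ref{dist}), the kernel (\ref{kernel}) at the points $x+ie^s$, $x'+ie^\sigma$ equals
$$
\frac{e^{(s+\sigma)/2}}2\cdot\frac{1_{\{|x-x'|<\varrho\}}}{\pi\sqrt{\varrho^2-(x-x')^2}},\qquad\varrho^2:=e^{s+\sigma}\bigl(2\cosh t-2\cosh(s-\sigma)\bigr)
$$
when $|s-\sigma|<t$, and it vanishes otherwise. The second factor is a probability density in $x-x'$, and $\varrho^2\leq e^{s+\sigma+t}$. The convolution of this density with $\chi$ is within $C(1+\varrho)$ of $1_J$ in $L^1(\R)$. Since $dA=e^{-\sigma}dx'd\sigma$,
$$
e^{-s/2}\int\chi(x)S_tf(x+ie^s)dx=\frac12\int_{s-t}^{s+t}\Bigl[I_f(\sigma)+O\bigl(e^{-\sigma/2}+e^{(s+t)/2}\bigr)\Bigr]d\sigma.
$$
Take $t=\frac T2+\tau$ and integrate against $\vartheta(s-\frac T2)ds$. By unfolding, the left side becomes $W(\tau)$. The error term contributes $O(Te^{T/2})$. Finally $s+t=T+O(1)$, so $\int_{s+t}^\infty I_f\leq C|J|e^{-T/2}$. This proves (\ref{W}).

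\step{3}{There are $B_n=B_n(f,\vartheta)=e^{\delta T+o(T)}$ such that, as distributions in $\sigma$,
\begin{equation}\label{flat}
\frac1{B_n}\int\vartheta(s)I_f(\sigma+s)ds\longrightarrow be^{-b\sigma/2}.
\end{equation}}
By (\ref{dist}), $\wt\psi$ is supported in $B(p,R)$ for some $R=\frac T2+o(T)$. So by (\ref{wavecount}),
$$
\psi\leq Ce^{T/4}N(\cdot,o,R)\leq Ce^{T/4+R/2}S_{R+1}\phi_o\leq Ce^{T/4+\delta R}F_0\,P_{R+1}(\phi_o/F_0).
$$
Since $P_{R+1}$ preserves $\cB$, we have $\psi/(A_nF_0)\in\cB$ for some $A_n=e^{T/4+\delta T/2+o(T)}$. Also $f/(CF_0)\in\cB$ for some $C$. The function $c$ of this pair satisfies
$$
c(\tfrac T2+\tau)=\frac{e^{-b\tau/2}W(\tau)}{A_n'},\qquad A_n':=\frac Cb\,A_ne^{bT/4}=e^{\delta T+o(T)}.
$$
By steps 1 and 2, and because $\delta>\frac12$, we have $c(\frac T2+\tau)\geq e^{-o(T)}$ for $\tau\in[C_0+2,C_0+3]$. Therefore $\bar c(\frac T2+\tau)\geq e^{-o(T)}$, uniformly for bounded $\tau$.

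The key lemma now shows that $\bar c(\frac T2+\tau)/\bar c(\frac T2)\to1$ locally uniformly in $\tau$. Applying $(1-L^{-2}\partial_\tau^2)^2$, we get $c(\frac T2+\tau)/\bar c(\frac T2)\to1$ as distributions. In other words $W(\tau)/B_n\to e^{b\tau/2}$, where $B_n:=A_n'\bar c(\frac T2)$. The error term in (\ref{W}) is $o(B_n)$. We discard it, differentiate in $\tau$, and obtain (\ref{flat}).

\step{4}{Fix one density $\vartheta_0$ as above, and let $a_n:=B_n(\phi_o,\vartheta_0)$. Then $\lambda_n/a_n$ is precompact. Every limit point $m$ is non-zero, is horocycle invariant, and satisfies (\ref{scaling}) for all $f\in C_c(M)$.}
By (\ref{flat}) and positivity, $\int_{-D}^DI_{\phi_o}(\sigma)d\sigma=O(a_n)$ for each $D$. Let $Q\subset T^1M$ be compact. For each $\om'\in Q$ there are $\sigma,t$, bounded in terms of $Q$, such that $g^\sigma h^t\om'$ is based at $o$. So for large $D$, the function
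$$
\int_{-D}^D\int_{-D}^D\phi_o\circ g^\sigma\circ h^t\,dt\,d\sigma
$$
is bounded away from zero on $Q$. Its $\lambda_n$--integral is $O(a_n)+O(1)$, and $a_n\to\infty$. This gives precompactness. Limit points are invariant because $a_n\to\infty$, and they are non-zero by (\ref{flat}).

Suppose $\lambda_n/a_n\to m$ along a subsequence. Then $I_f(\sigma)/a_n$ tends, locally boundedly, to the continuous function $I(\sigma):=e^{-\sigma/2}m(f\circ g^\sigma)$. By (\ref{flat}), $\int\vartheta(s)I(\sigma+s)ds$ is a multiple of $e^{-b\sigma/2}$. This holds for every $\vartheta$, so $I$ is itself a multiple of $e^{-b\sigma/2}$. As $\frac12-\frac b2=1-\delta$, this is (\ref{scaling}) for our $f$. Every function in $C_c^\infty(M)$ is the difference of two smooth compactly supported functions which dominate $\phi_o$, and the step follows.

\step{5}{$m$ satisfies (\ref{scaling}) for all $f\in C_c(T^1M)$.}
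Fix $\sigma_0$, and for $f\in C_c^\infty(T^1M)$ let
$$
H_f(\sigma):=m(f\circ g^{\sigma+\sigma_0})-e^{(1-\delta)\sigma_0}m(f\circ g^\sigma).
$$
By step 4, $H_f=0$ when $f$ is a function on $M$. Every $|f|$ is dominated by such a function, so we always have $H_f(\sigma)=O(e^{(1-\delta)\sigma})$.

Let $X,U,V$ be the vector fields on $T^1M=\G\backslash\mathrm{PSL}_2(\R)$ given by $\frac12\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. Then $H_{Xf}=H_f'$, and $H_{Uf}=0$ by horocycle invariance. The field $\Theta:=\frac12(U-V)$ rotates the fibers. Say that $f$ has {\em weight} $j\in\Z$ if $\Theta f=ijf$. The operators $E_\pm:=X\pm i(U-\Theta)$ satisfy $[\Theta,E_\pm]=\pm iE_\pm$, so they change the weight by $\pm1$. If $f$ has weight $j$, then
$$
H_{E_\pm f}=H_f'\pm jH_f.
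$$
Suppose $j\neq0$, and that $H$ vanishes for the weights of smaller absolute value. Then $H_f'=|j|H_f$. Since $|j|>1-\delta$, the growth bound forces $H_f=0$. By induction $H_f=0$ for all weights. Expanding in Fourier series along the fibers, we get $H_f=0$ for all $f$.

Thus $m=m_F$ for some ground state $F$, and proposition \ref{arcs} is proved, given the key lemma. \hfill$\Box$

\subsection*{Proof of the Key Lemma}
All constants here depend only on $\delta$, and integrals over $M$ are with respect to $\mu$. Let
$$
\eta:=\bar c(T),\qquad\Lambda:=\ln(2/\eta),\qquad\kappa:=k_0(T/4),\qquad k:=(k_0-\kappa)_+.
$$
We choose $T_0$ so large that $\eta\geq e^{-LT/8}$ implies $\kappa T\leq\eta/T$. For $t\in[\frac T4,\frac{3T}4]$ define
$$
u^0(t):=\int k(\tau)P_{t+\tau}f\,d\tau,\qquad v^0(t):=\int k(\tau)P_{T-t+\tau}f'\,d\tau,
$$
$$
u:=1+u^0/\eta,\qquad v:=1+v^0/\eta,\qquad\alpha:=\ln u,\qquad\beta:=\ln v,\qquad\rho:=uv.
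$$
Then $\Box u=0$, and $v$ is a backward solution. Both are smooth, equal to one outside a compact set, and $0\leq\alpha,\beta\leq\Lambda$. We shall estimate the energy
$$
\cE(t):=\cE_\alpha+\cE_\beta,\qquad\cE_\alpha:=\int\rho\,(|\nabla\alpha|^2+\alpha_t^2),\qquad\cE_\beta:=\int\rho\,(|\nabla\beta|^2+\beta_t^2).
$$

\step{1}{$|\alpha_t|,|\beta_t|\leq L$, and there is $B\leq C\Lambda/\eta$ which bounds each of
$$
|\Omega(u\ln u,v)|,\qquad|\Omega(u,v\ln v)|,\qquad\int\rho\,\alpha_t^2,\qquad\int\rho\,\beta_t^2.
$$}
We have $u^0,v^0\in\cB$ and $u^0_t=-\int k'(\tau)P_{t+\tau}f\,d\tau$. Since $|k'|=L(k+\kappa)$ on $[-\frac T4,\frac T4]$,
$$
|u^0_t|\leq L(u^0+r),\quad\text{where }r:=\kappa\int_{-T/4}^{T/4}P_{t+\tau}f\,d\tau\text{ satisfies }\|r\|_1,\|r\|_\infty\leq\eta.
$$
Hence $|u_t|\leq Lu$. The same estimates hold for $v$.

Let $Z:=\int u^0v^0$. By (\ref{glue}) and $k\leq k_0$, we have $\Omega(u^0,v^0)\leq b\eta$. So $bZ\leq b\eta+2L(Z+\eta)$, and $Z\leq2\eta$. It follows that
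$$
\int(u-1)v\leq\frac3\eta,\qquad\int|u_t|v\leq\frac L\eta\int(u^0+r)\Bigl(1+\frac{v^0}\eta\Bigr)\leq\frac{5L}\eta.
$$
Now $u\ln u\leq(1+\Lambda)(u-1)$, $|(u\ln u)_t|\leq(1+\Lambda)|u_t|$, and $\rho\alpha_t^2\leq L|u_t|v$. This bounds the first and third quantities. The other two are symmetric.

\step{2}{The entropy identity:
\begin{equation}\label{entropy}
\cE_\alpha=-\frac d{dt}\Omega(u\ln u,v)+2\int\rho\,\alpha_t^2.
\end{equation}}
Since $\Box u=0$, we have $\Box(u\ln u)=(u_t^2-|\nabla u|^2)/u$. Apply (\ref{pairing}).

\step{3}{The damping absorbs the last term:
\begin{equation}\label{damping}
b\int\rho\,\alpha_t^2\leq-\frac12\frac{d\cE_\alpha}{dt}+2L\cE.
\end{equation}}
Multiply $bu_t=\cL u-u_{tt}$ by $\alpha_tv$, and integrate by parts. Since $u_{tt}=u(\alpha_{tt}+\alpha_t^2)$,
\begin{align*}
b\int\rho\,\alpha_t^2&=-\int\rho\,\bigl(\nabla\alpha_t\cdot\nabla\alpha+\alpha_t\alpha_{tt}\bigr)-\int\rho\,\alpha_t\bigl(\nabla\alpha\cdot\nabla\beta+\alpha_t^2\bigr)\\
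&=-\frac12\frac{d\cE_\alpha}{dt}+\frac12\int\rho\,(\alpha_t+\beta_t)(|\nabla\alpha|^2+\alpha_t^2)-\int\rho\,\alpha_t\bigl(\nabla\alpha\cdot\nabla\beta+\alpha_t^2\bigr).
\end{align*}
Each of the last two terms is at most $L\cE$, because $|\alpha_t|,|\beta_t|\leq L$.

\step{4}{There is $t$ such that $\cE(t)\leq CB/T$.}
Combining (\ref{entropy}), (\ref{damping}) and $L=b/16$, we get
$$
\cE_\alpha\leq-\frac d{dt}\Bigl[\Omega(u\ln u,v)+\frac{\cE_\alpha}b\Bigr]+\frac\cE4.
$$
The substitution $t\mapsto T-t$ exchanges the roles of $u$ and $v$, and gives
$$
\cE_\beta\leq\frac d{dt}\Bigl[\Omega(u,v\ln v)+\frac{\cE_\beta}b\Bigr]+\frac\cE4.
$$
Adding, we see that $\cE\leq2\,d\Phi/dt$ for a function $\Phi$ with $|\Phi|\leq2B+\cE/b$.

By step 1, (\ref{entropy}) and its analogue for $\beta$, the integral of $\cE$ over any unit interval is at most $8B$. So there are $t_1\in[\frac T4,\frac T4+1]$ and $t_2\in[\frac{3T}4-1,\frac{3T}4]$ at which $\cE\leq8B$. Then $\int_{t_1}^{t_2}\cE\,dt\leq CB$, and the step follows.

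\step{5}{Conclusion.}
The equation for $u$ gives
$$
\Omega(u_t,v)=\int(v\,\cL u-u_tv_t)=-\int\rho\,(\nabla\alpha\cdot\nabla\beta+\alpha_t\beta_t),
$$
so $|\Omega(u_t,v)|\leq\cE(t)$. Also $\Omega(u^0_t,1)=\int\cL u^0=0$. Therefore, by (\ref{glue}),
\begin{align*}
\eta^2\,\Omega(u_t,v)=\Omega(u^0_t,v^0)&=-b\iint k'(\tau)k(\tau')c(T+\tau+\tau')\,d\tau\,d\tau'\\
&=b\,\bar c\,'(T)+O(\kappa T).
\end{align*}
The last equality holds because $0\leq c\leq1$ and $\|k-k_0\|_1+\|k'-k_0'\|_1=O(\kappa T)$. Taking $t$ from step 4, we get $|\bar c\,'(T)|\leq C\eta^2B/T+C\eta/T\leq C\eta\Lambda/T$. \hfill$\Box$

\section{Proof that a Generic Vector has Speed Zero}

\begin{prop}\label{converse}
Let $M$ be uniformly Liouville. Then $\delta=1$, and every vector which is generic or symmetrically generic for the volume has speed zero.
\end{prop}

When $\delta=1$ the ground states are the positive harmonic functions, which are constant here. So the proposition and theorem \ref{main} imply theorem \ref{iff}.

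\step{1}{For every $\e>0$ there is $R_1$ such that for all smooth $u\geq0$ on $M$, and all $z$,
\begin{equation}\label{gradient}
|\nabla u(z)|\leq\e u(z)+R_1\sup_{B(z,R_1)}|\Delta u|.
\end{equation}}
Otherwise there are counterexamples $(u_n,z_n)$ for $R_1=n$. Lift them to $\HH$, move $z_n$ to $i$ by an isometry, and normalize so that $|\nabla u_n(i)|=1$. Then $u_n(i)\leq1/\e$, and $\Delta u_n\to0$ locally uniformly. By the inhomogeneous Harnack inequality and interior estimates, a subsequence converges in $C^1_{\rm loc}$ to a non-negative harmonic function. This function is not constant, and it is invariant under a Chabauty limit of conjugates of $\G$. This is a contradiction.

\step{2}{$\delta=1$.}
Suppose that the bottom $\lambda_0$ of the spectrum is positive. Then $M$ has infinite area. The function $u:=(-\Delta)^{-1}\phi_o\in H^1(M)$ is positive, and harmonic outside a compact set. By (\ref{gradient}), $|\nabla\ln u|\to0$ at infinity. So $e^{\theta d_M(o,\cdot)}u$ is bounded away from zero for each $\theta>0$.

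We contradict this by Agmon's argument. If $\theta^2<\lambda_0$, and $\zeta$ is bounded and $\theta$--Lipschitz, then
$$
\lambda_0\|e^\zeta u\|_2^2\leq\|\nabla(e^\zeta u)\|_2^2\leq\int e^{2\zeta}u\phi_o\,dA+\theta^2\|e^\zeta u\|_2^2.
$$
Letting $\zeta$ increase to $\theta d_M(o,\cdot)$, we get $e^{\theta d_M(o,\cdot)}u\in L^2(M)$, which is impossible. So $\lambda_0=0$ and $\delta=1$.

\medskip
From now on $F_0=1$, $b=1$, and $P_t=e^{-t/2}S_t$. Let $\om$ be generic for the volume, let $f_1$ be as in lemma \ref{counts}, and set $a_T:=e^{-T}\int_0^{e^T}f_1(h^t\om)dt$. (In the symmetric case, use two-sided integrals.) This is positive for large $T$. In the remaining steps the constants $C$ do not depend on $\e$, $R_1$, $R$ or $T$.

\step{3}{For each $R$, if $T$ is large enough then
\begin{equation}\label{level}
C^{-1}a_T\leq e^{-T-\tau}N(w_T,o,T+\tau)\leq Ca_T\qquad\text{for all }|\tau|\leq R.
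\end{equation}}
The volume is invariant under the geodesic flow. So by (\ref{renorm}) and genericity, $\cA(f_1,g^T\om,T+\tau)\sim e^{T+\tau}a_T$ for each $\tau$. Lemma \ref{counts}(1) gives (\ref{level}) for integer $\tau$, and the monotonicity of $N$ gives it for the other $\tau$.

\step{4}{The displacement is bounded by a flux.}
Fix $\e\in(0,1)$, take $R_1\geq1$ from step 1, and let $R:=R_1e^{R_1}/\e$. Fix a probability density $k\in C_c^\infty(-1,1)$, and let $k_R(\tau):=k(\tau/R)/R$. For $R+1\leq t\leq T-R-1$ define
$$
u(t):=\int k_R(\tau)P_{t+\tau}\phi_o\,d\tau,\qquad v(t):=\int k_R(\tau)P_{T-t+\tau}\phi_{w_T}\,d\tau.
$$
The density $j:=uv+u_tv-uv_t$ obeys the conservation law
$$
j_t=\mathrm{div}(v\nabla u-u\nabla v).
$$
Its total mass $\Omega(u,v)$ is constant, and by (\ref{glue}), (\ref{wavecount}) and (\ref{level}) it is at least $a_T/C$. At $t=R+1$ it is supported in $B(o,2R+2)$, and at $t=T-R-1$ in $B(w_T,2R+2)$.

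Let $\ell:=(d_M(o,w_T)-4R-4)_+$. There is a $1$--Lipschitz function on $M$ which equals $0$ on the first ball and $\ell$ on the second. Integrating the conservation law against it, we get
\begin{equation}\label{flux}
\ell\,a_T\leq C\int_{R+1}^{T-R-1}\int_M\bigl(v|\nabla u|+u|\nabla v|\bigr)dA\,dt.
\end{equation}

\step{5}{The flux is small.}
Let
$$
Y_w(t,z):=\frac1R\int_{-R}^Re^{-t-\tau}N(z,w,t+\tau+1)d\tau.
$$
We have $\Delta u=u_t+u_{tt}$ and $|k_R'|+|k_R''|\leq C/R^2$. So by (\ref{wavecount}),
$$
u(t,z)\leq CY_o(t,z),\qquad\sup_{B(z,R_1)}|\Delta u(t,\cdot)|\leq\frac{Ce^{R_1}}R\,Y_o(t+R_1,z).
$$
By (\ref{gradient}) and the choice of $R$,
$$
|\nabla u(t,z)|\leq C\e\bigl[Y_o(t,z)+Y_o(t+R_1,z)\bigr].
$$
The same bounds hold for $v$, with $w_T$ and $T-t$ in place of $o$ and $t$. By lemma \ref{counts}(2) and step 3, for large $T$,
$$
\int_MY_o(t,z)Y_{w_T}(t',z)dA(z)\leq Ca_T\qquad\text{whenever }|t+t'-T|\leq R_1.
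$$
Thus the inner integral in (\ref{flux}) is at most $C\e a_T$. We conclude that $d_M(o,w_T)\leq C\e T+4R+4$ for all large $T$. Since $\e$ is arbitrary, $\om$ has speed zero. \hfill$\Box$

\section{Proof of the Theorem on Regular Covers}

Let $M$ and $G$ be as in theorem \ref{covers}. The injectivity radius is continuous and $G$--invariant, so $M$ has bounded geometry. Since $G$ is amenable, $\delta=1$ \cite{Br}.

The conjugates of $\G$ form a compact set, so $M$ is its own only geometric limit. Hence (a)$\Rightarrow$(c) is a case of theorem \ref{iff}. Clearly (c)$\Rightarrow$(b). The next proposition completes the cycle.

\begin{prop}\label{harmonic}
If {\rm(b)} holds, then {\rm(a)} holds, and $G$ has subexponential growth.
\end{prop}

(That (a) implies subexponential growth is a theorem of Polymerakis \cite{P}; see also \cite{BE,AK}. We do not use it.)

\step{1}{There is $C_1\geq1$ such that for every $\ell$ there is $\e_\ell>0$ with the following property. If $z,z'\in Go$, $d_M(z,z')\leq\ell$, $T\geq1/\e_\ell$, and $d_M(z,w)\leq\e_\ell T$, then
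$$
N(w,z',T)\leq C_1N(w,z,T).
$$}
Let $C,D,f_1$ be as in lemma \ref{counts}, with $C\geq1$, and set $C_1:=2Ce^{3D}$. By $G$--invariance we may take $z=o$, which leaves finitely many $z'$. Suppose the claim fails. Then there are $z'\in Go$, $T_n\to\infty$ and $q_n\in M$ such that
$$
d_M(o,q_n)=o(T_n),\qquad N(q_n,z',T_n)>C_1N(q_n,o,T_n).
$$
We may assume that $T_{n+1}\geq4T_n$ and $d_M(o,q_n)\leq T_n/(2D)$. Consider the path which goes from $o$ to $q_n$ along a shortest segment during $[T_n/2,T_n]$, returns during $[T_n,2T_n]$, and rests at $o$ at all other times. Lemma \ref{counts}(3) gives a vector $\om$ of speed zero with $d_M(w_{T_n},q_n)\leq D$.

Let $f_1'$ be the translate of $f_1$ by the deck transformation which takes $o$ to $z'$. By lemma \ref{counts}(1), (\ref{renorm}), and the genericity of $\om$,
$$
\frac{N(q_n,z',T_n)}{N(q_n,o,T_n)}\leq C\,\frac{\cA(f_1',g^{T_n}\om,T_n+D)}{\cA(f_1,g^{T_n}\om,T_n-2D)}\longrightarrow Ce^{3D}.
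$$
This is a contradiction.

\step{2}{Every positive harmonic function $F$ satisfies $\int_{B(o,r)}F\,dA\leq e^{o(r)}$, where $B(o,r)$ is the ball in $M$.}
The mean value property in $\HH$ says that
\begin{equation}\label{mean}
\int_MN(w,z,T)F(w)dA(w)=2\pi(\cosh T-1)F(z).
\end{equation}
Let $d_0$ be the diameter of $G\backslash M$. Fix $\ell\geq4d_0$, and for $r\geq1$ set $T:=(r+d_0)/\e_\ell$. Given $w\in B(o,r)$, choose $o=z_0,z_1,\ldots,z_n\in Go$ within $d_0$ of a shortest segment from $o$ to $w$, so that
$$
d_M(z_{i-1},z_i)\leq\ell,\qquad d_M(z_n,w)\leq d_0,\qquad n\leq2r/\ell+1.
$$
By step 1 and (\ref{roblin}),
$$
N(w,o,T)\geq C_1^{-n}N(w,z_n,T)\geq C_1^{-n}N(T-d_0)\geq C_1^{-2r/\ell}e^{T-o(r)}.
$$
So (\ref{mean}) gives $\int_{B(o,r)}F\,dA\leq C_1^{2r/\ell}e^{o(r)}$. Since $\ell$ is arbitrary, the step follows. The case $F=1$ shows that $G$ has subexponential growth.

\step{3}{$F$ is constant.}
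The heat kernel of $\HH$ at time $T\geq1$ is at least $C^{-1}T^{-1/2}e^{-T}$ at distances up to $T$ \cite{DM}. The heat kernel of $M$ is its sum over $\G$, and by bounded geometry it is at most $Ce^{-d_M(w,z)^2/5T}$ \cite{G}. Hence
$$
N(w,z,T)\leq C\sqrt T\,e^Te^{-d_M(w,z)^2/5T}.
$$
Also $N(w,z,T)=0$ if $d_M(w,z)>T$. So by step 2, for fixed $z$ and $\e>0$, the set $\{w:d_M(o,w)>\e T\}$ contributes $o(e^T)$ to (\ref{mean}). On its complement we use step 1. Letting $T\to\infty$, we get $F(z')\leq C_1F(z)$ for all $z,z'\in Go$.

By the local Harnack inequality, $\sup F\leq C\inf F$, and this holds for every positive harmonic $F$. If $F$ were not constant, then $F-\inf F$ would violate it. \hfill$\Box$

\subsection*{The Sarig--Schapira Criterion}
The logarithm of a positive eigenfunction is Lipschitz, by Harnack's inequality. So every vector of speed zero satisfies (\ref{SS}), and the criterion implies (b). By proposition \ref{harmonic}, it fails when $G$ has exponential growth.

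Now let $G$ be virtually nilpotent. Replacing $G\backslash M$ by a finite cover, we may assume that $G$ is nilpotent. Then (a) holds \cite{LyS}, and so does (c). It remains to show that (\ref{SS}) implies speed zero.

For every homomorphism $\varphi:G\to\R$ there is a minimal positive eigenfunction such that $F\circ\xi=e^{\varphi(\xi)}F$ for all $\xi\in G$ \cite{LiP}. Choose $\xi_n\in G$ with $d_M(\xi_no,w_n)\leq d_0$. Then the increments $\xi_n^{-1}\xi_{n+1}$ are bounded, and (\ref{SS}) gives $\varphi(\xi_n)=o(n)$ for all $\varphi$. We claim that for any such sequence in a finitely generated nilpotent group, the word length $|\xi_n|$ is $o(n)$.

We use induction on the nilpotency class $s$. The abelian case is clear. Let $s\geq2$, and let $Z$ be the last non-trivial term of the lower central series. It is central, and its own word length $|z|_Z$ is comparable to $|z|^s$ \cite[chapter 14]{DK}. By induction, the image of $\xi_n$ in $G/Z$ has length $o(n)$.

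Fix $k$, and cut $[0,n]$ into $k$ nearly equal intervals. This writes $\xi_0^{-1}\xi_n$ as a product of $k$ elements of length at most $Cn/k$, whose images in $G/Z$ have length $o(n)$. For large $n$ the $i$-th of them is $\zeta_iz_i$, where $|\zeta_i|=o(n)$, $z_i\in Z$ and $|z_i|\leq2Cn/k$. Since the $z_i$ are central,
$$
|\xi_n|\leq o(n)+|z_1\cdots z_k|\leq o(n)+C\bigl(k(n/k)^s\bigr)^{1/s}=o(n)+Ck^{\frac1s-1}n.
$$
Letting $k\to\infty$ proves the claim. So $\om$ has speed zero, and theorem \ref{covers} is proved. \hfill$\Box$

\section{An Example with Critical Exponent One Half}\label{half}

\begin{prop}
There is a hyperbolic surface with $\delta=\frac12$ on which no vector with a bounded geodesic ray is symmetrically generic for any Radon measure, or satisfies the conclusion of theorem \ref{main}.
\end{prop}
\begin{proof}
Let $n_1<n_2<\cdots$ grow very fast, and set $r_j:=1/(n_j\ln^2n_j)$, $\ell_j:=-2\ln r_j$. The {\em $j$-th batch} consists of $2n_j$ half discs of radius $r_j$, with centers equally spaced in $[2^{-j},\frac32\cdot2^{-j}]$. All these half discs are disjoint. Pair up those of each batch, and to a pair with centers $x,x'$ assign the map $z\mapsto x'-r_j^2/(z-x)$. These maps freely generate a Schottky group $\G$. Take $o=i$. Its orbit is bounded in $\mathbb C$, so $e^{-d(o,\gamma o)}$ is comparable to $\mathrm{Im}\,\gamma o$.

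If $\gamma$ is a reduced word, then $(\mathrm{Im}\,\gamma o)^{1/2}$ is a product of factors $r/|z-x|$, one for each letter. Here $x,r$ are the center and radius of a half disc, and $z$ is either $i$ or a point of another half disc. For any such $z$, the sum of all the possible factors is at most
$$
C\sum_j2^jr_jn_j\ln n_j=C\sum_j\frac{2^j}{\ln n_j}<\frac12.
$$
So the Poincar\'e series converges at $\frac12$. The generators alone give $N(\ell_j+C)\geq n_j$. Hence $\delta=\frac12$.

The group generated by the first $j-1$ batches has exponent less than $\frac12$, because the corresponding finite sum stays below one when its terms are raised to a power slightly less than one. In any other word, the first letter to be applied from the remaining batches contributes a factor of at most $C2^jr_j$. So for large $j$, such a word moves $o$ by more than $\ell_j-2j$. If $n_j$ is large enough in terms of $n_1,\ldots,n_{j-1}$, it follows that $N(\ell_j-2j)\leq e^{-j^2}n_j$. Thus $N(R+1)/N(R)$ is unbounded.

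Let $\om$ have a bounded geodesic ray, and put it in standard position. Given a non-negative $f\in C_c(T^1M)$, there is $C_2$ such that $\int_{-e^R}^{e^R}f(h^t\om)dt\leq CN(R+C_2)$ for all $R\geq1$. Next choose $p\in\G o$ at a bounded distance from $ie^{R-C_3}$, with $C_3$ so large that the strip of lemma \ref{below} lies in $\{|\mathrm{Re}\,z|\leq e^R/2\}$. By (\ref{doubling}), at least $N(R+C_2+1)$ points $q\in\G o$ have $d(o,q)=R+O(1)$. Their images $q^\ast$ lie in the strip, at a bounded distance from the horocycle. So there is $f'\in C_c(M)$ with $\int_{-e^R}^{e^R}f'(h^t\om)dt\geq N(R+C_2+1)$ for all large $R$. The ratio of the integrals of $f'$ and $f$ is therefore unbounded.
\end{proof}

\section{A Question}

Our results concern the measures at the bottom of the spectrum. They do not describe the generic points of the measures attached to other positive eigenfunctions, which are known for $\Z^d$--covers by \cite{SS}.

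For the volume on Liouville regular covers of compact surfaces, they leave the Sarig--Schapira criterion undecided in one case: when the deck group has intermediate growth and all positive harmonic functions are constant. Theorem \ref{covers} identifies the generic points there, so what remains is a problem in potential theory.

\subsection*{Question:} {\em On such a cover, does condition {\rm(\ref{SS})} imply speed zero?}

\end{document}
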